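\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dimH}{\dim_{\mathcal H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp existence and absence of fractal freezing]{The supercooled Stefan problem: sharp existence and the absence of fractal freezing for maximal solutions}
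\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the supercooled Stefan problem on an arbitrary bounded open subset of $\R^d$. We first prove the conjecture of Choi, Kim and Kim characterizing the initial data that admit a global weak solution, and deduce the exact threshold for programmed fractal freezing. We then extend the structure theorem of Chu, Kim and Munoz for maximal solutions to data with no slack and no boundary regularity, and identify the transition zone exactly. By a unique continuation argument, we show that the set on which a maximal solution freezes at any given positive time has dimension at most $d-1$, however strong the supercooling. Finally, examples show that the dimension bounds for the transition zone are optimal, that slack does not prevent fractal freezing at time zero, and that subcritical data can nucleate when $d\ge2$.
\end{abstract}

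\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the supercooled Stefan problem
\begin{equation}\label{eq:stefan}
\begin{cases}
\eta_t-\frac12\Delta\eta=(\chi_{\{\eta>0\}})_t&\text{in }(0,\infty)\times\R^d,\\
\eta\ge0,\quad\eta(0,\cdot)=\mu&\text{on }\R^d,
\end{cases}
\end{equation}
in which $-\eta$ is the temperature of water below its freezing point and $\{\eta=0\}$ is ice. Throughout, $U\subset\R^d$ is a bounded open set, and $\mu\in L^\infty(\R^d)$ is positive in $U$ and zero outside. The \emph{freezing time} and the \emph{transition zone} of a weak solution (Definition \ref{def:weak}) are
\[
s(x):=\inf\{t>0:\eta(t,x)=0\},\qquad\Sigma:=\{0<s<\infty\}.
\]

For a single front in one dimension there is a detailed theory \cite{DNS,Mun}. In higher dimensions, Kim and Kim \cite{KK} related \eqref{eq:stefan} to optimal Brownian stopping. Choi, Kim and Kim \cite{CKK} used this relation to construct \emph{maximal} solutions on Lipschitz domains, under a slack condition on $\mu$. Chu, Kim and Munoz \cite{CKM} proved that general weak solutions can freeze on prescribed fractals, whereas maximal solutions have an almost open transition zone, in whose interior the regularity theory of Engelstein, Kim and Munoz \cite{EKM} applies. Maximal solutions are unique when $d=1$ \cite{CKM,ChKM}.

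Our purpose is to bring the two structure theorems of \cite{CKM} to a sharp form. This requires knowing which data admit a solution, and we begin with that question.

\begin{definition}\label{def:K}
Let $\cK=\cK(\mu,U)$ be the set of $v\in C^1(\R^d)$ such that
\[
v\ge0,\qquad v=0\ \text{outside }U,\qquad 0\le\nu_v:=\mu+\Delta v\le\chi_U .
\]
We say that $\mu$ satisfies condition $(C)$ if some $v\in\cK$ is positive a.e.\ in $U$. We say that $\mu$ has \emph{slack} if $\nu_v\le1-\delta$ for some $v\in\cK$ and $\delta>0$.
\end{definition}

Suppose that $U=(\overline U)^\circ$, as is the case for Lipschitz domains. Then the $\nu_v$ are exactly the densities $\nu\le\chi_U$ that can be reached from $\mu$ by a Brownian motion stopped before it leaves $U$ \cite[Prop.~3.3]{CKM}. In the notation of \cite{CKM}, $\cK\ne\emptyset$ thus means $\mu\in\cS_0(U)$, and slack means $\mu\in\cS_\delta(U)$ for some $\delta>0$. The optimal stopping time from $\mu$ to $\nu_v$ is zero exactly for the particles that start in $\{v=0\}$ \cite[Sec.~2]{CKM}, so $(C)$ is the condition of the same name in \cite[Sec.~1]{CKK}. There it was shown to be necessary for existence and conjectured to be sufficient. Our first result proves the conjecture.

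\begin{theorem}[Sharp existence criterion]\label{thm:existence}
Problem \eqref{eq:stefan} has a weak solution if and only if $\mu$ satisfies $(C)$. More precisely, if $v\in\cK$ is positive a.e.\ in $U$, then there is a weak solution with $\{s>0\}=\{v>0\}$.
\end{theorem}

Condition $(C)$ contains the hypothesis of \cite{CKK}. For continuous data with $|\{\mu=1\}|=0$ it reduces to $\cK\neq\emptyset$, but for rough data it does not.

\begin{proposition}\label{prop:C}
\begin{enumerate}
\item[(i)] If $\mu$ has slack, then $(C)$ holds.
\item[(ii)] If $\cK\ne\emptyset$, $\mu$ is continuous in $U$ and $|\{\mu=1\}|=0$, then $(C)$ holds.
\item[(iii)] If $d\ge2$ and $U\neq\emptyset$, there is $\mu$ with $\frac12\le\mu<1$ a.e.\ in $U$ for which \eqref{eq:stefan} has no weak solution.
\end{enumerate}
\end{proposition}

In \cite[Thm.~1.2]{CKM}, the freezing set is made to contain a given closed null set, at time zero if $\sup\mu<1$, and at all large times if $\mu$ has slack and $|\{\mu=1\}|=0$. Theorem \ref{thm:existence} identifies the positive times at which this is possible, and lets one prescribe the set exactly.

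\begin{theorem}[Threshold for programmed freezing]\label{thm:programmed}
\begin{enumerate}
\item[(i)] Suppose that $\|\mu\|_{L^\infty(K)}<1$ for every compact $K\subset U$. For every relatively closed null set $F\subset U$ there is a weak solution with $U\cap\{s=0\}=F$.
\item[(ii)] Let $\eta_0$ be any weak solution, let $T>0$, and let $U_T:=\{\eta_0(T,\cdot)>0\}$. Then $\eta_0(T,\cdot)\le1$ if and only if, for every relatively closed null set $F\subset U_T$, some weak solution equals $\eta_0$ for $t<T$ and has $F\subset\{s=T\}$. If $\eta_0(T,\cdot)<1$, one can arrange that $U_T\cap\{s=T\}=F$.
\end{enumerate}
\end{theorem}

We turn to maximal solutions. A \emph{weight} is a bounded positive function $u\in C^2(U)$ with $\Delta u<0$. Following \cite{CKK}, consider
\begin{equation}\label{eq:primal}
\cP(\mu,u):=\inf_{v\in\cK}\int u\,\nu_v .
\end{equation}
The \emph{initial potential} $\frac12\int_0^\infty\eta\,dt$ of a weak solution belongs to $\cK$, and $\eta$ is \emph{maximal} for $u$ if this potential minimizes \eqref{eq:primal}. Such a solution maximizes $\iint(-\Delta u)\eta$ among weak solutions.

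\begin{theorem}[Exact structure of the transition zone]\label{thm:structure}
Assume $(C)$ and $|\{\mu=1\}|=0$, and let $u$ be a weight. Then there is a unique maximal solution for $u$. There is a harmonic function $\psi$ on the open set $E:=\{s>0\}$ such that, with $f:=\psi-u$,
\begin{equation}\label{eq:exact}
\Sigma=\{f>0\}\cup\{f=0,\ \nabla f=0\},\qquad A:=\Sigma\setminus\Sigma^\circ=\{f=0,\ \nabla f=0\}\cap\overline{\{f<0\}}.
\end{equation}
Moreover $\dimH(E\cap\p\Sigma)\le d-1$. In particular $\dimH A\le d-1$, and if $u$ is real analytic then $\dimH A\le d-2$.
\end{theorem}

For Lipschitz $U$ and data with slack, the dimension bounds are \cite[Thm.~1.3]{CKM}, and the inclusion of $\Sigma$ in the right side of \eqref{eq:exact} is \cite[Prop.~5.3]{CKM}. Without slack, the existence and uniqueness of maximal solutions were open in general \cite[Rem.~2.10]{CKM}. Neither of our two hypotheses can be dropped, by Proposition \ref{prop:C}(iii) and Remark \ref{rem:mu=1}.

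It is shown in \cite[Cor.~5.4]{CKM} that the freezing set of a maximal solution has dimension at most $d-1$ outside a zero-dimensional set of times, and at all positive times if $\mu\le1$. Whether fractal freezing can occur when $\sup\mu>1$ was left open. Our main regularity result says that it cannot.

\begin{theorem}[No fractal freezing]\label{thm:nofractal}
Under the assumptions of Theorem \ref{thm:structure}, the maximal solution satisfies
\begin{equation}\label{eq:slices}
\dimH\{x:s(x)=T\}\le d-1\qquad\text{for every }T\in(0,\infty).
\end{equation}
Moreover, the set of singular free boundary points $(s(x),x)$ with $x\in\Sigma^\circ$ has parabolic Hausdorff dimension at most $d-1$.
\end{theorem}

A free boundary point is singular if the free boundary near it is not a smooth hypersurface moving with finite speed. The previous bound on these points was $d$, or $d-1$ when $\eta<1$ \cite[Thm.~1.1]{EKM}. Any smooth front attains \eqref{eq:slices}. We do not know whether $\{s=T\}$ has locally finite $\cH^{d-1}$ measure in $E$.

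Our last theorem shows that these results cannot be improved in several natural directions.

\begin{theorem}[Sharpness]\label{thm:examples}
Let $d\ge2$. Each of the following occurs for a maximal solution on a ball $U$, with data $\mu\in C^\infty(\overline U)$ having slack and satisfying $|\{\mu=1\}|=0$.
\begin{enumerate}
\item[(i)] $\cH^{d-1}(A)>0$ for a smooth weight, and $\dimH A=d-2$ for a polynomial weight. In both cases $\sup\mu<1$.
\item[(ii)] $U\cap\{s=0\}$ is any prescribed compact null set, and the weight is quadratic.
\item[(iii)] $\sup\mu<1$, $u=2-|x|^2$, and ice nucleates at a positive time: for some ball $D\Subset U$ one has $0<\min_{\overline D}s<\min_{\p D}s$.
\end{enumerate}
\end{theorem}

Parts (ii) and (iii) answer two more questions from the introduction of \cite{CKM}. Slack gives no regularity of the initial freezing set, and for $d\ge2$ the value $1$ is not a threshold for nucleation.

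\subsection{Main ideas}
In \cite{CKK}, slack is used to produce an optimizer in $L^1(U)$ for the dual of \eqref{eq:primal}. Section \ref{sec:existence} avoids this step. Along a dual maximizing sequence $\psi_n\ge0$, every $v\in\cK$ bounds $\int v\,\Delta\psi_n$, so Harnack's inequality gives local compactness wherever some element of $\cK$ is positive. The limit may be $+\infty$, but it still forces the optimal density to be a characteristic function. To prevent instantaneous freezing, we optimize only over potentials lying above half of a given one. Theorem \ref{thm:programmed} follows in Section \ref{sec:programmed}.

Section \ref{sec:zone} proves Theorem \ref{thm:structure}. It follows \cite[Sec.~5]{CKM}, with a new barrier showing that every critical zero of $f$ freezes in finite time. The barrier exploits the narrowness of $\{f<0\}$ at such a point, in analogy with the persistence of acute corners in Hele-Shaw flow \cite{KLV}.

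Section \ref{sec:fractal} proves Theorem \ref{thm:nofractal}. By \cite[Thm.~1.3]{EKM}, large freezing sets can only come from points where the potential agrees with a linear function of time to infinite order. That paper excludes such points, by a frequency argument, for nontrivial solutions of the obstacle problem on all of $\R^d$. We prove a local version: one such point forces a whole component of $\Sigma^\circ$ to freeze at once. We use Poon's frequency \cite{Poon}, the cancellation on the contact set from \cite{FRS,EKM}, and the localization method of Escauriaza, Fern\'andez and Vessella \cite{EFV}. The structure of $\Sigma$ then rules out such a component. We derive \eqref{eq:slices} by a direct blow-up argument, so only the last assertion of Theorem \ref{thm:nofractal} relies on the estimates of \cite{EKM}.

The examples are constructed in Section \ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

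We write $\cN$ for the Newtonian kernel, with $\Delta\cN=\delta_0$, and $\Delta^{-1}g:=\cN*g$. Subharmonic functions are taken upper semicontinuous. The following is \cite[Def.~2.1]{CKM}, with the equation integrated in time.

\begin{definition}\label{def:weak}
A function $0\le\eta\in L^2((0,\infty);H^1(\R^d))$ is a weak solution of \eqref{eq:stefan} if the sets $\{\eta(t,\cdot)>0\}$ lie in $U$, are nonincreasing in $t$, exhaust $U$ up to a null set as $t\downarrow0$, and
\begin{equation}\label{eq:weak}
\eta(t,\cdot)-\chi_{\{\eta(t,\cdot)>0\}}=\mu-\chi_U+\tfrac12\Delta\int_0^t\eta(t',\cdot)\,dt'\qquad\text{for a.e. }t>0.
\end{equation}
\end{definition}

We recall some facts about weak solutions from \cite{KK}, \cite[Thm.~7.2]{CKK} and \cite[Sec.~2]{CKM}. One has $\eta\le\|\mu\|_\infty$. The \emph{potential} $w(t,x):=\frac12\int_t^\infty\eta(t',x)\,dt'$ is Lipschitz, $C^1$ in $x$, and locally in $W^{2,1}_p$ for all $p<\infty$. It tends to $0$ uniformly as $t\to\infty$, and it solves
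\begin{equation}\label{eq:obstacle}
w_t-\tfrac12\Delta w=-\tfrac12\chi_\Sigma\,\chi_{\{w>0\}},\qquad v:=w(0,\cdot)\in\cK,\qquad\nu_v=\chi_\Sigma .
\end{equation}
As in \cite{CKM}, we always use the representative of $\eta$ with $\{\eta>0\}=\{w>0\}=\{t<s(x)\}$ for $t>0$. It is caloric on this open set. In particular $\{s>0\}=\{v>0\}$, so $v>0$ a.e.\ in $U$ and $(C)$ is necessary. By the comparison principle for \eqref{eq:obstacle}, $v$ determines $\eta$.

\begin{lemma}[Green identity, {\cite[Lem.~3.2(i)]{CKM}}]\label{lem:green}
Let $O$ be a bounded open set, and let $0\le v\in C^1(\R^d)$ vanish outside $O$, with $\Delta v\in L^\infty$. Then $\int_O\psi\,\Delta v=\int_Ov\,d(\Delta\psi)$ for every subharmonic $\psi\in L^1(O)$.
\end{lemma}

Combining this with the test functions $\cN(\cdot-x)$, one sees as in \cite[Prop.~3.3]{CKM} that a density $0\le\nu\le\chi_U$ equals $\nu_v$ for some $v\in\cK$ if and only if
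\begin{equation}\label{eq:order}
\int\psi\mu\le\int\psi\nu\qquad\text{for every subharmonic }\psi\in L^1(U).
\end{equation}

We also need to pass from potentials to solutions. The next lemma is a variant of \cite[Thm.~7.4]{CKK}. We give a proof, since we use it on rough sets and with no hypothesis on $\{\mu=1\}$.

\begin{lemma}[From potentials to solutions]\label{lem:solution}
Let $v\in\cK$ be positive a.e.\ in $U$, and suppose that $\nu:=\nu_v=\chi_{U\setminus\Gamma}$ a.e.\ for an open set $\Gamma\subset U$. Then $v$ is the initial potential of a weak solution.
\end{lemma}

\begin{proof}
Let $\beta_\e$ be smooth and nondecreasing, with $\beta_\e=0$ on $(-\infty,0]$ and $\beta_\e=1$ on $[\e,\infty)$. Let $w^\e$ be the bounded solution of
\[
w^\e_t-\tfrac12\Delta w^\e=-\tfrac12\nu\beta_\e(w^\e),\qquad w^\e(0,\cdot)=v+\e .
\]
Then $w^\e\ge0$, and $\eta^\e:=-2w^\e_t$ solves $\eta^\e_t-\frac12\Delta\eta^\e+\frac12\nu\beta_\e'(w^\e)\eta^\e=0$ with initial value $\mu$. Hence $0\le\eta^\e\le\|\mu\|_\infty$, $\iint|\nabla\eta^\e|^2\le\int\mu^2$, and $\Delta w^\e$ is bounded. A subsequence of $w^\e$ converges locally uniformly to a function $0\le w\le v$, nonincreasing in $t$. By Poincar\'e's inequality, $\eta:=-2w_t\in L^2((0,\infty);H^1)$. We have
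\begin{equation}\label{eq:limit}
\eta+\Delta w=\nu\chi_{\{w>0\}},
\end{equation}
by uniform convergence on $\{w>0\}$, and because both sides vanish a.e.\ on $\{w=0\}$. Letting $t\to\infty$ along times where $\eta\to0$ in $L^2$, we find that $\lim_{t\to\infty}w$ is subharmonic and compactly supported, hence zero. Thus $w=\frac12\int_t^\infty\eta$.

If $w(t_0,x_0)>0$, then for small $\e$ the function $\eta^\e$ is caloric in a fixed cylinder $(0,t_0+r)\times B_r(x_0)$. So $\eta$ dominates the solution of the heat equation there with initial value $\mu$ and zero lateral data, which is positive. Thus $\{\eta>0\}=\{w>0\}$. In $(0,\infty)\times\Gamma$, $w$ is caloric with a.e.\ positive initial value, so it is positive. Therefore $\chi_{\{w>0\}}=\nu\chi_{\{w>0\}}+\chi_\Gamma$ a.e., and \eqref{eq:limit} gives $\eta-\chi_{\{\eta>0\}}=-\Delta w-\chi_\Gamma$. Subtracting $\mu-\chi_U=-\Delta v-\chi_\Gamma$ yields \eqref{eq:weak}.
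\end{proof}

\section{Duality without slack and existence of solutions}\label{sec:existence}

In this section we describe the minimizer of \eqref{eq:primal} whenever $\cK\neq\emptyset$, and prove Theorem \ref{thm:existence} and Proposition \ref{prop:C}. Set
\[
U_*:=\bigcup_{v\in\cK}\{v>0\}.
\]
Since $\cK$ is convex and compact in $C^1$, a countable convex combination gives $v_*\in\cK$ with $\{v_*>0\}=U_*$. Thus $(C)$ is equivalent to $|U\setminus U_*|=0$.

\subsection{Saturation of the optimal density}

\begin{lemma}[Harnack alternative]\label{lem:harnack}
Let $\psi_n\ge0$ be subharmonic in a connected open set $O$, with $\Delta\psi_n$ locally bounded as measures. Then a subsequence converges either to a subharmonic function, in $L^1_{\rm loc}$ and a.e., or to $+\infty$ a.e.
\end{lemma}

\begin{proof}
Cover $O$ by countably many balls $B\Subset O$. On each, write $\psi_n=h_n-g_n$, where $g_n\ge0$ is the Green potential of $\Delta\psi_n|_B$. Then $g_n$ is bounded in $L^1(B)$, and $h_n\ge0$ is harmonic. By Harnack's inequality and a diagonal argument, we may assume that on each ball $h_n$ is either locally bounded or tends to $+\infty$ locally uniformly. In the first case $\psi_n$ is bounded in $L^1_{\rm loc}(B)$. In the second, $\psi_n\to+\infty$ in measure on $B$. Overlapping balls must be in the same case, hence all balls are. We conclude by the $L^1_{\rm loc}$ compactness of bounded families of subharmonic functions.
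\end{proof}

The next fact is a special case of the main result of \cite{APR}, and has a short direct proof.

\begin{lemma}\label{lem:level}
If $\psi$ is subharmonic and $u\in C^2$ has $\Delta u<0$, then $|\{\psi=u\}|=0$.
\end{lemma}

\begin{proof}
Let $f=\psi-u$. If the claim fails, there is $x_0$ with $f(x_0)=0$ at which $\{f>0\}$ has density zero. Let $M(r)=\sup_{B_r(x_0)}f^+$. For small $r$, the mean value inequality for $f^+$ gives
\[
M(r)\le\frac{|\{f>0\}\cap B_{2r}(x_0)|}{|B_r|}M(2r)\le\tfrac18M(2r),
\]
so $M(r)=O(r^3)$. But $f-c|x-x_0|^2$ is subharmonic near $x_0$ for some $c>0$, so $M(r)\ge cr^2$, a contradiction.
\end{proof}

\begin{proposition}[Saturation]\label{prop:saturation}
Assume that $\cK\ne\emptyset$, and let $u$ be a weight. Then \eqref{eq:primal} has a unique minimizer $v$. There is a subharmonic function $\psi$ on $U_*$, harmonic in $\{v>0\}$, such that
\[
\nu_v=\chi_{\{\psi>u\}}\ \text{ a.e.\ in }U_*,\qquad\nu_v=\mu\ \text{ a.e.\ in }U\setminus U_* .
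\]
In particular, if $(C)$ holds, then $\nu_v=\chi_{U\setminus\Gamma}$ a.e.\ for the open set $\Gamma=\{\psi<u\}$.
\end{proposition}

\begin{proof}
A minimizer exists by compactness. Apply the minimax theorem \cite{Sion} to $\int u\nu+\int\psi(\mu-\nu)$, where $\nu$ ranges over the weak-$*$ compact set $\{0\le\nu\le\chi_U\}$ and $\psi$ over the cone of subharmonic functions in $L^1(U)$. By \eqref{eq:order}, we obtain the duality of \cite{CKK} in the form
\[
\cP(\mu,u)=\sup_\psi J(\psi),\qquad J(\psi):=\int\psi\mu-\int(\psi-u)^+ .
\]
Since $u>0$ and $\mu\ge0$, we have $J(\psi^+)\ge J(\psi)$. So there is a maximizing sequence $\psi_n\ge0$. For every $v\in\cK$, Lemma \ref{lem:green} gives
\begin{equation}\label{eq:gap}
\int u\nu_v-J(\psi_n)=\int v\,d(\Delta\psi_n)+\int(\psi_n-u)^+(1-\nu_v)+\int(u-\psi_n)^+\nu_v ,
\end{equation}
and the three terms on the right are nonnegative.

Taking $v=v_*$ in \eqref{eq:gap} shows that $\Delta\psi_n$ is locally bounded in $U_*$. By Lemma \ref{lem:harnack}, along a subsequence, $\psi_n\to\psi$ a.e.\ in $U_*$. On each component, either $\psi\equiv+\infty$, or $\psi$ is subharmonic and the convergence also holds in $L^1_{\rm loc}$.

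Now let $v$ be any minimizer, so that the left side of \eqref{eq:gap} tends to zero. By Fatou's lemma, $\nu_v=1$ a.e.\ on $\{\psi>u\}$ and $\nu_v=0$ a.e.\ on $\{\psi<u\}$. By Lemma \ref{lem:level}, $\nu_v=\chi_{\{\psi>u\}}$ a.e.\ in $U_*$. On components where $\psi\not\equiv+\infty$, the first term in \eqref{eq:gap} shows that $v\,\Delta\psi=0$. On the other components, replace $\psi$ by the constant $1+\sup u$, which does not change $\{\psi>u\}$. On $U\setminus U_*$ we have $v=0$, hence $\Delta v=0$ a.e. Since $\psi$ does not depend on the minimizer, $\nu_v$, and with it $v$, is unique.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Necessity was noted in Section \ref{sec:prelim}. Let $v\in\cK$ be positive a.e.\ in $U$, and set
\[
U_1:=\{v>0\},\qquad\mu_1:=\mu+\tfrac12\Delta v=\tfrac12(\mu+\nu_v)\ge\tfrac12\mu .
\]
Then $v/2\in\cK(\mu_1,U_1)$, so the data $(\mu_1,U_1)$ satisfy $(C)$. Proposition \ref{prop:saturation}, with any weight, gives $v_1\in\cK(\mu_1,U_1)$ and an open set $\Gamma$ such that $\mu_1+\Delta v_1=\chi_{U_1\setminus\Gamma}$ a.e. The function $v_1+v/2$ belongs to $\cK(\mu,U)$, is positive exactly on $U_1$, and has density $\chi_{U\setminus\Gamma}$ a.e. Lemma \ref{lem:solution} completes the proof.
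\end{proof}

\subsection{On condition $(C)$}

\begin{lemma}[Local lifting]\label{lem:lift}
Let $v_0\in\cK$, $x_0\in U$ and $c\in(0,1)$. If $\nu_0:=\nu_{v_0}\le1-c$ a.e.\ near $x_0$, then $x_0\in U_*$.
\end{lemma}

\begin{proof}
We may assume that $v_0(x_0)=0$. Then $\nu_0$ does not vanish a.e.\ in any neighborhood of $x_0$, since $\Delta v_0=-\mu<0$ there would violate the strong minimum principle. Choose $r$ so that $\nu_0\le1-c$ in $B_{3r}(x_0)\subset U$, and let $g=c\nu_0\chi_{B_r(x_0)}$ and $\rho=\chi_{B_{2r}}/|B_{2r}|$. The function $\cN*\rho-\cN$ is positive in $B_{2r}$ and zero outside. So $z:=\Delta^{-1}(\rho*g-g)$ is nonnegative, positive at $x_0$, and zero outside $B_{3r}(x_0)$. Since $0\le\nu_0-g+\rho*g\le1$, we have $v_0+z\in\cK$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:C}]
Part (i) is immediate from Lemma \ref{lem:lift}.

For (ii), let $v_0$ be the least nonnegative function with $\Delta v_0\le1-\mu$ in $\R^d$. It solves the obstacle problem $\Delta v_0=(1-\mu)\chi_{\{v_0>0\}}$, and it lies below every element of $\cK$. Hence $v_0\in\cK$, with $\nu_{v_0}=\mu\le1$ a.e.\ on $\{v_0=0\}$. In the open set $U\cap\{\mu<1\}$, the free boundary $\p\{v_0>0\}$ is locally porous, and so null \cite[Ch.~3]{PSU}. The interior points of $\{v_0=0\}$ in this open set belong to $U_*$ by Lemma \ref{lem:lift}. Since $|\{\mu=1\}|=0$, we conclude that $|U\setminus U_*|=0$.

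For (iii), let $(x_j)_{j\ge1}$ be dense in $U$, and let $L_j$ be a line through $x_j$. Put $m_j=\exp(-\dist(\cdot,L_j)^{-2})$ where $\dist(\cdot,L_j)<2^{-j}$, and $m_j=\frac12$ elsewhere. Since $d\ge2$, almost every point of $U$ lies in finitely many of these tubes, so $m:=\inf_jm_j>0$ a.e.\ in $U$. Let $\mu=(1-m)\chi_U$, and let $v\in\cK$.

Fix $j$ and $r<2^{-j}$. Within distance $r$ of $L_j$ we have $\Delta v\le\lambda:=e^{-1/r^2}$. Place points $y_0=x_j,y_1,\dots$ along $L_j$ at spacing $r/4$, and let $b_k$ be the mean of $v$ over $B_{r/4}(y_k)$. For $y\in B_{r/4}(y_{k+1})$, the ball $B_{3r/4}(y)$ contains $B_{r/4}(y_k)$, and the mean of $v$ over it is at most $v(y)+\lambda r^2$. Averaging in $y$ gives $b_k\le3^d(b_{k+1}+\lambda r^2)$. Since $b_k=0$ for some $k\le C/r$, we get $b_0\le e^{C/r}\lambda$. Letting $r\to0$ gives $v(x_j)=0$. Thus $v\equiv0$, and $(C)$ fails.
\end{proof}

\section{Programmed freezing}\label{sec:programmed}

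By Theorem \ref{thm:existence}, prescribing a freezing set amounts to finding a potential that vanishes on it. As in \cite[Sec.~4]{CKM}, we remove the set from the domain and then concatenate solutions.

\begin{proof}[Proof of Theorem \ref{thm:programmed}]
For (i), Lemma \ref{lem:lift}, applied in $U\setminus F$ with $v_0=0$, gives $v\in\cK$ with $\{v>0\}=U\setminus F$. Now apply Theorem \ref{thm:existence}.

For (ii), let $w_0$ be the potential of $\eta_0$. The function $\mu_T:=\eta_0(T,\cdot)$ is real analytic in $U_T$. It is not identically $1$ on any component of $U_T$. Otherwise $w_0(T,\cdot)$ would be positive and superharmonic in that component, with zero value and gradient on its boundary, contrary to Hopf's lemma. Hence $|\{\mu_T=1\}|=0$.

Suppose that $\mu_T\le1$. Lemma \ref{lem:lift}, applied in $U_T\setminus F$ with $v_0=0$, gives an element of $\cK(\mu_T,U_T)$ that vanishes on $F$ and is positive on $(U_T\setminus F)\cap\{\mu_T<1\}$. By Theorem \ref{thm:existence}, there is a weak solution $\eta_1$ with data $\mu_T$ whose freezing time has the same two properties. Let $\eta=\eta_0$ for $t<T$, and $\eta(t,\cdot)=\eta_1(t-T,\cdot)$ for $t>T$. Letting $t\downarrow T$ in \eqref{eq:weak} for $\eta_0$ gives
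\[
\mu_T-\chi_{U_T}=\mu-\chi_U+\tfrac12\Delta\int_0^T\eta_0\,dt .
\]
Adding this to \eqref{eq:weak} for $\eta_1$ shows that $\eta$ is a weak solution. It has the required freezing set.

Conversely, suppose that $\mu_T(x_0)>1$, and let $\eta$ be a weak solution equal to $\eta_0$ for $t<T$. Its potential satisfies $\Delta w\le1-\eta\le-c<0$ near $x_0$ for $t$ slightly less than $T$. So $w(T,\cdot)\ge0$ is strictly superharmonic near $x_0$, and $w(T,x_0)>0$. Thus $F=\{x_0\}$ cannot freeze at time $T$.
\end{proof}

\section{The transition zone of maximal solutions}\label{sec:zone}

Proposition \ref{prop:saturation} determines $\Sigma$ up to a null set. We now decide which of the remaining points freeze.

\begin{proposition}[Pointwise description of $\Sigma$]\label{prop:pointwise}
Let $\eta$ be a weak solution, and let $E=\{s>0\}$. Suppose that $\chi_\Sigma=\chi_{\{f>0\}}$ a.e.\ in $E$, where $f\in C^2(E)$ and $\Delta f>0$. Then \eqref{eq:exact} holds.
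\end{proposition}

\begin{proof}
The first two cases are as in \cite[Prop.~5.3]{CKM}. In $\{f<0\}$, $w$ is caloric with positive initial value, so $s=\infty$. Next, let $f(x_0)=0$ and $\nabla f(x_0)\ne0$. Some ball in $\{f<0\}$ has $x_0$ on its boundary, and $w(t,\cdot)$ is positive and superharmonic in that ball. If $w(t,x_0)=0$, then $\nabla w(t,x_0)=0$, contradicting Hopf's lemma. So $s(x_0)=\infty$.

Now let $f(x_0)=0$ and $\nabla f(x_0)=0$, and translate $x_0$ to the origin. Set
\[
M=D^2f(0),\qquad c=\frac{\tr M}{2d}>0,\qquad P(x)=c|x|^2-x\cdot Mx .
\]
Then $\Delta P=-\tr M$. By Taylor's formula, $P\ge\frac c2|x|^2$ on $\{f\le0\}\cap B_\rho$ for small $\rho$. Take a smooth $\theta:\R\to(0,\infty)$ with $\theta(a)=a$ for $a\ge c/4$, and let $p(x)=|x|^2\theta(P(x)/|x|^2)$. This function is $2$-homogeneous, $C^{1,1}$, and positive away from $0$. It satisfies $\Delta p=-\tr M$ a.e.\ on $\{f\le0\}\cap B_\rho$. For small $\kappa>0$ and any $t_0$, it follows that
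\[
\Phi(t,x):=\kappa\big(p(x)+\tfrac12(t_0-t)\tr M\big)\qquad\text{satisfies}\qquad\Phi_t-\tfrac12\Delta\Phi\ge-\tfrac12\chi_{\{f>0\}}\ \text{ a.e.\ in }B_\rho .
\]
On the parabolic boundary of $(t_0-1,t_0)\times B_\rho$, $\Phi$ is bounded below by a positive constant independent of $t_0$. So $w\le\Phi$ there if $t_0$ is large. By \eqref{eq:obstacle}, $w-\Phi$ is subcaloric on $\{w>\Phi\}\subset\{w>0\}$. Hence $w(t_0,0)\le\Phi(t_0,0)=0$, and $x_0\in\Sigma$. If $f(x_0)>0$, the same argument applies with $\Phi=\kappa(|x|^2+t_0-t)$.

This proves the formula for $\Sigma$. If $f\ge0$ near a point, then all nearby zeros of $f$ are critical, so the point lies in $\Sigma^\circ$. A point of $\overline{\{f<0\}}$ does not lie in $\Sigma^\circ$. This gives the formula for $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Let $v$ and $\psi$ be given by Proposition \ref{prop:saturation}. Almost everywhere on $U\cap\{v=0\}$ we have $\mu=\nu_v\in\{0,1\}$, so this set is null. By Lemma \ref{lem:solution}, $v$ is the initial potential of a weak solution, which is then the unique maximal solution. Since $\psi$ is harmonic in $E=\{v>0\}$, Proposition \ref{prop:pointwise} applies to $f=\psi-u$.

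As observed in \cite{CKM}, the set $\{f=0\}\supset E\cap\p\Sigma$ is covered by the $C^1$ hypersurfaces $\{f=0,\ \nabla f\ne0\}$ and $\{f_{x_i}=0,\ f_{x_ix_i}>0\}$, $1\le i\le d$. So its dimension is at most $d-1$.

Let $x_0\in A$, and choose coordinates $x=(x',x_d)$ with $f_{x_dx_d}(x_0)>0$. There is a cylinder $B'\times I\Subset E$ around $x_0$ such that
\begin{equation}\label{eq:box}
f_{x_dx_d}>0\ \text{ in }B'\times I,\qquad f>0\ \text{ on }\overline{B'}\times\p I,
\end{equation}
and such that $f(x',\cdot)$ attains its minimum $m(x')$ over $I$ at an interior point $\gamma(x')$, with $\gamma\in C^1$. Within the cylinder, $A$ is contained in the graph of $\gamma$ over $\{m=0\}$. Since $x_0\in\overline{\{f<0\}}$, the function $m$ takes negative values. If $u$ is analytic, so are $\gamma$ and $m\not\equiv0$. Then $\{m=0\}\subset\R^{d-1}$ has dimension at most $d-2$.
\end{proof}

\section{Unique continuation and absence of fractal freezing}\label{sec:fractal}

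In this section we prove Theorem \ref{thm:nofractal}. Until Section \ref{subsec:maximal}, $\eta$ is an arbitrary weak solution and $\Omega$ is a component of $\Sigma^\circ$. Fix $T>0$, pass to the backward time $\tau=(T-t)/2$, and set
\[
W(\tau,x):=w(T-2\tau,x),\qquad h:=W-\tau .
\]
By \eqref{eq:obstacle},
\begin{equation}\label{eq:h}
h_\tau+\Delta h=-\chi_{\{W=0\}}\qquad\text{in }(0,T/2)\times\Omega .
\end{equation}
In these variables, ``caloric'' refers to the operator $\p_\tau+\Delta$.

\subsection{A local frequency bound}
Fix a point of $\Omega$ and translate it to the origin. Let $B_R\Subset\Omega$, and take $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_R$. Define
\[
H(\tau):=\tau^{-2-d/2}\int(\zeta h)^2(\tau,x)\,e^{-|x|^2/4\tau}\,dx .
\]

\begin{proposition}[Finite order of vanishing]\label{prop:doubling}
If $s\not\equiv T$ in $B_R$, there are $K,\tau_0>0$ such that
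\begin{equation}\label{eq:doubling}
H(\theta\tau)\ge\theta^KH(\tau)>0\qquad\text{for }0<\tau\le\tau_0,\quad 0<\theta\le1 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a Gaussian lower bound.} Take $x_1$ and $\rho$ with $|x_1|<\rho<R$ and $s(x_1)\ne T$. For small $\tau$, we have $h(\tau,x_1)=-\tau$ if $s(x_1)<T$, and $h(\tau,x_1)\ge w(T,x_1)-\tau\ge\tau$ if $s(x_1)>T$. Since $h$ is Lipschitz, $|h(\tau,\cdot)|\ge\tau/2$ on $B_{c\tau}(x_1)\subset B_\rho$. Thus, for $\tau\le\tau_0$,
\begin{equation}\label{eq:Hlower}
H(\tau)\ge c\,\tau^{d/2}e^{-\rho^2/4\tau}.
\end{equation}

\emph{Step 2: self-similar variables.} Let $\tau=e^\sigma$, $x=\sqrt\tau\,y$, and $g(\sigma,y)=\tau^{-1}(\zeta h)(\tau,x)$. Norms and inner products are those of $L^2(e^{-|y|^2/4}dy)$, so that $H=\|g\|^2$. In this space $L:=\Delta-\frac y2\cdot\nabla$ is symmetric. By \eqref{eq:h},
\[
g_\sigma+Lg+g=(\p_\tau+\Delta)(\zeta h)=\chi g+\xi ,
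\]
where $\chi$ is the indicator of $\{W=0,\ |x|<R\}$, and $\xi$ is bounded and vanishes for $|x|<R$. Here we used that $g=-1$ where $\chi=1$. For the same reason, $\chi g_\sigma=0$ a.e. By \eqref{eq:Hlower},
\begin{equation}\label{eq:error}
\|\xi\|^2/H\le C\tau^{-d}e^{-(R^2-\rho^2)/4\tau},
\end{equation}
which is bounded and integrable over $\sigma\le\log\tau_0$.

\emph{Step 3: almost monotonicity.} Set
\[
\cE=\|\nabla g\|^2-\|g\|^2,\quad N=\cE/H,\quad a=\|\chi g\|^2,\quad p=\langle g,g_\sigma-\tfrac12\xi\rangle,\quad b=\tfrac12\langle g,\xi\rangle .
\]
Since $g$ is locally in $W^{2,1}_2$ and compactly supported in $y$, $H$ and $\cE$ are locally absolutely continuous. With primes denoting derivatives in $\sigma$,
\begin{gather*}
H'=2(p+b),\qquad\cE=-\langle g,Lg+g\rangle=p-b-a,\\
\cE'=-2\langle g_\sigma,Lg+g\rangle=2\|g_\sigma-\tfrac12\xi\|^2-\tfrac12\|\xi\|^2 .
\end{gather*}
The last equality uses $\chi g_\sigma=0$. By the Cauchy--Schwarz inequality and the identity $p+b=\cE+a+2b$,
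\[
H^2N'\ge2p^2-\tfrac12H\|\xi\|^2-2(p-b-a)(p+b)=2a\cE+2(a+b)^2-\tfrac12H\|\xi\|^2 .
\]
Hence $(N^+)'\ge-\|\xi\|^2/(2H)$, and \eqref{eq:error} shows that $N$ is bounded above for $\sigma\le\log\tau_0$. Finally, since $a\le H$,
\[
(\log H)'=2(\cE+a+2b)/H\le2N+2+2\|\xi\|/\sqrt H\le K .
\]
Integrating gives \eqref{eq:doubling}.
\end{proof}

\begin{proposition}[Unique continuation]\label{prop:uc}
If $s\equiv T$ on a nonempty open subset of $\Omega$, then $s\equiv T$ in $\Omega$.
\end{proposition}

\begin{proof}
Let $O$ be the interior of $\Omega\cap\{s=T\}$, and let $x_0\in O$. For $x$ near $x_0$ and $\tau>0$, $h$ is caloric and bounded, and $h(0,\cdot)=0$ there. So $h$ is smooth up to $\tau=0$, and $\p_\tau^jh(0,\cdot)=(-\Delta)^jh(0,\cdot)=0$ near $x_0$ for all $j$. Thus $H$, centered at $x_0$, is $O(\tau^j)$ for every $j$. By Proposition \ref{prop:doubling}, $s\equiv T$ on every ball $B_R(x_0)\Subset\Omega$. So $O$ contains the ball of radius $\dist(x_0,\p\Omega)$ about each of its points $x_0$. It is therefore relatively closed, and equals $\Omega$.
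\end{proof}

\subsection{Dimension of the freezing sets}
We use the classification of blow-ups from \cite{CPS,Bla}, as recalled in \cite[Sec.~2.1]{EKM}. If $0\in\Omega$, $s(0)=T$ and $r_k\to0$, then a subsequence of
\[
W_k(\tau,y):=r_k^{-2}W(r_k^2\tau,r_ky)
\]
converges locally uniformly on $[0,\infty)\times\R^d$ to one of
\begin{equation}\label{eq:blowups}
\tfrac12(\mathbf e\cdot y)_+^2\quad(|\mathbf e|=1),\qquad m\tau+\tfrac12My\cdot y\quad(m\ge0,\ M\ge0,\ m+\tr M=1).
\end{equation}

\begin{proposition}[Dichotomy]\label{prop:dichotomy}
Either $s\equiv T$ in $\Omega$, or $Z:=\Omega\cap\{s=T\}$ satisfies $\dimH Z\le d-1$.
\end{proposition}

\begin{proof}
Assume that $s\not\equiv T$ in $\Omega$. By Proposition \ref{prop:uc}, \eqref{eq:doubling} holds at every point of $\Omega$. Suppose that $\cH^\beta(Z)>0$ for some $\beta>d-1$. By the density theorem for Hausdorff content \cite[2.10.19]{Fed}, there are a point of $Z$, say $0$, and radii $r_k\to0$ such that $Z_k:=r_k^{-1}Z\cap\overline{B_1}$ satisfies $\cH^\beta_\infty(Z_k)\ge c>0$. After passing to the subsequences chosen below, let $Z_\infty$ be the compact set of accumulation points of sequences $y_k\in Z_k$. Every neighborhood of $Z_\infty$ contains $Z_k$ for large $k$, so $\cH^\beta_\infty(Z_\infty)\ge c$. We will reach a contradiction by placing $Z_\infty$ in the zero set of a nontrivial real analytic function.

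\emph{Step 1: two barrier inequalities.} Let $h_k=W_k-\tau$ and $y_k\in Z_k$. Consider the caloric polynomial $P=|y-y_k|^2-2d\tau$ and a cylinder $Q=(0,\e)\times B_\rho(y_k)$. Its parabolic boundary $\p_pQ$ consists of the lateral side and the face $\tau=\e$. We claim that, for $0\le\kappa\le\frac1{2d}$ and $k$ large,
\begin{equation}\label{eq:barriers}
\min_{\p_pQ}(h_k+\kappa P)\le0\le\max_{\p_pQ}(h_k-\kappa P).
\end{equation}
The first inequality is the minimum principle, since $h_k$ is supercaloric by \eqref{eq:h} and $h_k(0,y_k)=0$. Suppose that the second fails. For small $\tau'>0$, the function
\[
h_k-\kappa P+(1-2d\kappa)\tau'=W_k-\kappa|y-y_k|^2-(1-2d\kappa)(\tau-\tau')
\]
is then nonpositive on $\p_pQ$ and on $\{W_k=0,\ \tau\ge\tau'\}$, and it is caloric in $\{W_k>0\}$. So it is nonpositive at $(\tau',y_k)$. But there it equals $W_k(\tau',y_k)$, which is positive because $s(r_ky_k)=T$.

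\emph{Step 2: blow-ups that depend on $y$.} Let $W_\infty$ be a limit as in \eqref{eq:blowups}. It vanishes on $\{0\}\times Z_\infty$. If $W_\infty$ is a polynomial with $M\ne0$, then $Z_\infty\subset\ker M$. Suppose that $W_\infty=\frac12(\mathbf e\cdot y)_+^2$. Then $\mathbf e\cdot y\le0$ on $Z_\infty$. If $\mathbf e\cdot y<0$ at some $y\in Z_\infty$, then $W_k\to0$ on a cylinder around $y$, contradicting the second inequality in \eqref{eq:barriers} with $\kappa=\frac1{4d}$. So $Z_\infty\subset\mathbf e^\perp$. There remains the case $W_\infty=\tau$.

\emph{Step 3: the second blow-up.} Let $\lambda_k=H(r_k^2)^{1/2}$, $q_k=h_k/\lambda_k$, and $\zeta_k(y)=\zeta(r_ky)$. By \eqref{eq:doubling}, $\lambda_k\ge cr_k^K$, and
\begin{equation}\label{eq:qnorm}
\tau^{-d/2}\int(\zeta_kq_k)^2(\tau,y)\,e^{-|y|^2/4\tau}\,dy=\frac{\tau^2H(r_k^2\tau)}{H(r_k^2)}\ge\tau^{K+2}\qquad(0<\tau\le1),
\end{equation}
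with equality at $\tau=1$. Since $h\le0$ on $\{W=0\}$, Kato's inequality and \eqref{eq:h} give
\[
(\p_\tau+\Delta)|\zeta_kq_k|\ge-C\lambda_k^{-1}\chi_{\{|y|\ge R/r_k\}} .
\]
We apply Duhamel's formula from $\tau=1$, and consider $0\le\tau\le\frac12$. By \eqref{eq:qnorm} at $\tau=1$ and the Cauchy--Schwarz inequality, the initial term is at most
\[
C\Big(\int e^{-|y-z|^2/2}e^{|z|^2/4}\,dz\Big)^{1/2}=Ce^{|y|^2/4}.
\]
The source contributes at most $C\lambda_k^{-1}e^{-c/r_k^2}\le C$ if $|y|\le R/(2r_k)$, and at most $C\lambda_k^{-1}\le Ce^{|y|^2/4}$ otherwise. Hence
\begin{equation}\label{eq:qbound}
|\zeta_kq_k|\le Ce^{|y|^2/4}\qquad\text{on }[0,\tfrac12]\times\R^d .
\end{equation}

Since $W_k\to\tau$, $q_k$ is caloric on any compact subset of $\{\tau>0\}$ for large $k$. So a subsequence converges locally uniformly in $(0,\frac12)\times\R^d$ to a caloric function $q$. By \eqref{eq:qbound}, $q$ extends smoothly to $\tau=0$, and $q(0,\cdot)$ is real analytic. By dominated convergence, $q$ inherits the lower bound \eqref{eq:qnorm} for $\tau<\frac12$. If $q(0,\cdot)$ were identically zero, $q$ would vanish to infinite order at the origin, and by \eqref{eq:qbound} its Gaussian integral would be $O(\tau^j)$ for all $j$. Thus $q(0,\cdot)\not\equiv0$. Also $\lambda_k\to0$, because $\lambda_kq_k=W_k-\tau\to0$ and $q\not\equiv0$.

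\emph{Step 4: $q(0,\cdot)$ vanishes on $Z_\infty$.} Suppose that $y_k\to y_\infty$ along a subsequence, with $y_k\in Z_k$ and $b:=q(0,y_\infty)\ne0$. Choose $\rho<\frac12$ so that $|q-b|\le|b|/2$ on $[0,\rho^2]\times\overline{B_{2\rho}}(y_\infty)$, and let $C_0$ bound $|q_k|$ on this set. Put $\Lambda=4C_0/\rho^2$, and take $\e>0$ so small that $2d\e\le\rho^2/2$ and $2d\Lambda\e\le|b|/8$. On the lateral side of $Q$ we have $\Lambda P\ge2C_0$. On the face $\tau=\e$ we have $\Lambda P\ge-|b|/8$ and, for large $k$, $(\operatorname{sign}b)\,q_k\ge|b|/4$. Hence
\[
(\operatorname{sign}b)\,h_k+\Lambda\lambda_kP>0\qquad\text{on }\p_pQ .
\]
Since $\Lambda\lambda_k\le\frac1{2d}$ for large $k$, this contradicts one of the inequalities in \eqref{eq:barriers}.

In every case $\dimH Z_\infty\le d-1$, which contradicts $\cH^\beta_\infty(Z_\infty)>0$.
\end{proof}

\subsection{Maximal solutions}\label{subsec:maximal}
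For local solutions of the obstacle problem, the first alternative in Proposition \ref{prop:dichotomy} does occur \cite{EKM}. We now exclude it for maximal solutions.

\begin{lemma}[No component freezes at once]\label{lem:nojump}
Under the assumptions of Theorem \ref{thm:structure}, $s$ is nonconstant on every component $\Omega$ of $\Sigma^\circ$.
\end{lemma}

\begin{proof}
Suppose that $s\equiv T$ in $\Omega$. Then $w(T,\cdot)=0$ on $\overline\Omega$, so $s\le T$ on $\p\Omega$.

We first show that $E\cap\p\Omega=\emptyset$. A point $x_0\in E\cap\p\Omega$ would belong to $A$. Take the cylinder \eqref{eq:box} around it, and consider its subsets
\[
D^\pm=\{f>0,\ \pm(x_d-\gamma(x'))>0\}\subset\Sigma^\circ .
\]
Each is connected, since it consists of vertical segments reaching one end of the cylinder. The sets $\{f=0\}$ and $\{x_d=\gamma(x')\}$ are null, and $f\ge0$ in $\Omega$. So $\Omega$ meets one of $D^\pm$, and therefore contains it. Suppose that it contains $D^+$, the other case being symmetric. Choose $x'$ with $m(x')<0$. The larger zero of $f(x',\cdot)$ gives a point of $\overline{D^+}\subset\overline\Omega$ at which $f=0$ and $f_{x_d}>0$. By \eqref{eq:exact}, $s=\infty$ at this point, a contradiction.

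Thus $\Omega$ is a component of $E$. For $\varphi\in C_c^\infty(\R^d)$, the function $\chi_\Omega\varphi$ is a difference of bounded subharmonic functions on $E$. Lemma \ref{lem:green}, applied to $w(t,\cdot)$ on $E$, gives $\Delta(\chi_\Omega w)=\chi_\Omega\Delta w$ in $\R^d$. Hence
\[
(\p_t-\tfrac12\Delta)(\chi_\Omega w)=-\tfrac12\chi_\Omega\qquad\text{in }(0,T)\times\R^d .
\]
Differentiating in $t$, we see that $\chi_\Omega\eta$ solves the heat equation in $(0,T)\times\R^d$. Being analytic and compactly supported in $x$, it vanishes. This contradicts $\eta>0$ in $(0,T)\times\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nofractal}]
The set $\{s=T\}$ is covered by $A$ and the countably many components of $\Sigma^\circ$. So \eqref{eq:slices} follows from Theorem \ref{thm:structure}, Proposition \ref{prop:dichotomy} and Lemma \ref{lem:nojump}.

For the last assertion we use \cite[Thm.~1.3]{EKM}. It applies to bounded solutions of $w_t-\Delta w=-\chi_{\{w>0\}}$ with $w\ge0$, $w_t\le0$ and $\{w>0\}=\{w_t<0\}$. It states that their singular set has parabolic dimension at most $d-1$ after removing the points $(t_0,x_0)$ at which $w-(t_0-t)^+$ vanishes to infinite order. After rescaling time, our $w$ is such a solution over each component of $\Sigma^\circ$. At a removed point, the function $H$ would be $O(\tau^j)$ for all $j$. This is impossible by Lemma \ref{lem:nojump} and Propositions \ref{prop:uc} and \ref{prop:doubling}.
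\end{proof}

\section{Sharpness, initial freezing and nucleation}\label{sec:examples}

We prove Theorem \ref{thm:examples} by choosing the transition zone first and the data afterwards. Let $U$ be a ball, and let $f\in C^\infty(\overline U)$ have $\Delta f>0$. Then $u=C-f$ is a weight for large $C$. All the densities $\nu_v$ have the same mass, and $\chi_{\{f>0\}}$ maximizes $\int f\nu$ over $0\le\nu\le\chi_U$. Consequently,
\begin{equation}\label{eq:verify}
\text{if $v\in\cK$ and $\nu_v=\chi_{U\setminus\{f<0\}}$, then $v$ minimizes \eqref{eq:primal}.}
\end{equation}

\subsection{Optimality of the dimension bounds}

\begin{proof}[Proof of Theorem \ref{thm:examples}(i)]
Let $\varphi\in C^\infty(\R^{d-1})$ satisfy $\varphi\le1$ and $\emptyset\neq\{\varphi>0\}\subset\{|x'|<\frac12\}$. Let $f=x_d^2-\e\varphi(x')$, with $\e\le\frac14$ so small that $\Delta f>0$ on $\overline{B_5}$. Then $\Gamma:=\{f<0\}\subset B_1$. Choose a ball $D\subset\Gamma$, and let $U$ be the concentric ball of radius $4$, so that $B_3\subset U\subset B_5$. Let $\rho\le1/(2|B_1|)$ be a smooth radial probability density supported in $B_2$. With $\delta=|D|/|U|$, define
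\[
\mu=(1-\delta)\chi_U-\rho*\chi_{\Gamma\setminus D},\qquad v=\Delta^{-1}(\delta\chi_U-\chi_D)+\Delta^{-1}(\rho*\chi_{\Gamma\setminus D}-\chi_{\Gamma\setminus D}).
\]
Then $\mu\in C^\infty(\overline U)$ and $\frac14\le\mu\le1-\delta$ in $U$. Both terms of $v$ are nonnegative and vanish outside $U$, and the first is positive in $U$. Also $\nu_v=\chi_{U\setminus\Gamma}$. By \eqref{eq:verify} and Proposition \ref{prop:pointwise}, the maximal solution has
\[
A=\big(\{\varphi=0,\ \nabla\varphi=0\}\cap\overline{\{\varphi>0\}}\big)\times\{0\}.
\]
First let $C_1\subset\{|x'|<\frac12\}$ be compact and nowhere dense, with positive $(d-1)$-dimensional measure. Take $\varphi\ge0$ with $\{\varphi>0\}=\{|x'|<\frac12\}\setminus C_1$. Then $A\supset C_1\times\{0\}$. Next take $\varphi=x_1^2(\frac14-|x'|^2)$. Then $A\supset\{x_1=x_d=0,\ |x'|\le\frac12\}$, so $\dimH A=d-2$ by Theorem \ref{thm:structure}.
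\end{proof}

\subsection{Initial freezing and nucleation}
Let $U=B_1$, $u=2-|x|^2$ and $f=|x|^2-\frac1{64}$, so that $\{f<0\}=B_{1/8}$. Fix $x_0$ with $|x_0|=\frac34$, and let $D=B_{1/8}(x_0)$. We use three auxiliary functions.
\begin{itemize}
\item A smooth radial $m$ with $0\le m\le\frac12$, $\{m>0\}=B_{1/2}$ and $\int m=|B_{1/8}|$. Then $v_1:=\Delta^{-1}(m-\chi_{B_{1/8}})$ is nonnegative and vanishes outside $B_{1/2}$.
\item A radial $z\in C^\infty(\overline U)$, positive in $U$, with $z=|\nabla z|=0$ on $\p U$ and $\Delta z=1$ for $\frac14\le|x|\le1$. We extend it by zero.
\item A function $0\le\phi\in C_c^\infty(D)$ with $\Delta\phi\le\frac12$ and $\phi(x_0)>z(x_0)$.
\end{itemize}
To construct $\phi$, take a smooth radial probability density $\rho$ supported in $B_{1/10}$, and set $\phi=c\,\Delta^{-1}(\rho-\e^{-d}\rho(\cdot/\e))(\cdot-x_0)$, where $c\rho\le\frac12$. Since $d\ge2$, $\phi(x_0)\to\infty$ as $\e\to0$.

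For $V\in C^\infty(\overline U)$ equal to $z$ outside $D$, and for $\kappa>0$, put
\[
\mu[V]=\chi_U-m-\kappa\Delta V,\qquad v[V]=v_1+\kappa V .
\]
For small $\kappa$ we have $\mu[V]\ge\frac14$ in $U$. If $V\ge0$, then $v[V]\in\cK(\mu[V],U)$ has density $\chi_{U\setminus B_{1/8}}$, so it is the minimizer by \eqref{eq:verify}. Considering $|x|\le\frac14$ and $|x|>\frac14$ separately, we also see that for all small $\kappa$,
\begin{equation}\label{eq:sub}
\tfrac14\le\mu[z-\lambda\phi]\le1-\tfrac\kappa2\quad\text{in }U,\qquad0\le\lambda\le1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:examples}(ii)]
Choose a ball $D'\Subset D$ on which $\phi>z$. By translation and scaling, we may assume that the given set $F$ lies in $D'$. Let $\theta\ge0$ be smooth, with $\{\theta=0\}=F$ and $\theta=1$ outside $D'$.

Write $D'\setminus F$ as a union of closed dyadic cubes with disjoint interiors. Let $\vartheta$ be a smooth sum of bump functions, one supported in each cube, each positive and analytic in the interior of its cube. Then $\Delta\vartheta\ne0$ a.e.\ in $D'$. Hence the sets $D'\cap\{\Delta(\theta z+\alpha\vartheta)=0\}$, $\alpha>0$, are pairwise disjoint up to null sets, and one of them is null. Let $V=\theta z+\alpha\vartheta$ for this $\alpha$, and let $\mu=\mu[V]$ with $\kappa$ small.

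We have $\mu\ne1$ a.e.\ in $D'$, and $\mu=\mu[z]<1$ elsewhere. The function $v_0=\kappa(V-z+\phi)$ is nonnegative and vanishes outside $D$, and $\mu+\Delta v_0=\mu[z-\phi]$. So $\mu$ has slack, by \eqref{eq:sub}. The maximal solution has initial potential $v[V]$, whose zero set in $U$ is $F$.
\end{proof}

\begin{remark}\label{rem:mu=1}
If $F$ is a closed ball and $V=\theta z$, the same construction gives data with slack for which the minimizer of \eqref{eq:primal} vanishes on $F$. It is then not the initial potential of a weak solution. So the hypothesis $|\{\mu=1\}|=0$ cannot be removed from Theorem \ref{thm:structure}, although Theorem \ref{thm:existence} does not need it.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:examples}(iii)]
Fix $\kappa$ as in \eqref{eq:sub}, and let $\lambda_*\in(0,1)$ be the supremum of those $\lambda$ for which $z-\lambda\phi>0$ in $U$. For $0<\lambda<\lambda_*$, the maximal solution with data $\mu[z-\lambda\phi]$ has initial potential $v=v[z-\lambda\phi]$. This is positive in $U$, so $s>0$ in $U$. Since $\eta\le1$, we have $w(t,\cdot)\ge v-t/2$. Hence $s\ge2c_0$ on $\p D$, where $c_0=\kappa\min_{\p D}z$.

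Suppose that $s>c_0$ throughout $D$. Then $\eta$ solves the heat equation in $(0,c_0]\times D$ with initial value at least $\frac14$. So $\eta\ge c_1$ on $(0,c_0]\times\supp\phi$, with $c_1>0$ independent of $\lambda$. This gives $v\ge c_0c_1/2$ on $\supp\phi$, which is false for $\lambda$ close to $\lambda_*$. For such $\lambda$, the lower semicontinuous function $s$ satisfies $0<\min_{\overline D}s\le c_0<\min_{\p D}s$.
\end{proof}

\end{document}
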